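\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dA}{\mathrm{d}A}
\newcommand{\tP}{\widetilde{P}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\turn}{turn}
\DeclareMathOperator{\var}{var}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}[remark]{Definition}
\theoremstyle{plain}
\newtheorem{lemma}[remark]{Lemma}
\newtheorem{proposition}[remark]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\title[Geodesic tracking and vorticity gradients]{Geodesic tracking and exponential growth of vorticity gradients}
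\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the incompressible Euler equation on a torus with holes, for instance the flow through a periodic array of obstacles. We prove that any nonconstant vorticity of one sign, carried by a fast enough mean flow of irrational direction, has a gradient whose $L^1$ norm grows at least exponentially for all time. This gives open sets of smooth initial data with exponential growth, without any symmetry assumption. By reflection, we obtain smooth solutions with exponential growth on closed hyperbolic surfaces of every genus $g\ge 2$. The proof uses \emph{geodesic tracking}. The conservation laws force the mean flow to turn forever, the geodesics that track typical fluid particles then cross themselves at a definite rate, and these crossings stretch the level curves of the vorticity.
\end{abstract}

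\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $M$ be a compact connected oriented Riemannian surface, possibly with boundary, and let $\dA$ be its area form. We call a vector field \emph{admissible} if it is smooth, divergence free and tangent to $\partial M$. A solution of the Euler equation is a family $u(t)$ of admissible fields such that
\begin{equation}\label{eq:euler}
\partial_t u+\nabla_u u=-\nabla p
\end{equation}
for some functions $p(t)$ on $M$. Its \emph{vorticity} is the function $\omega$ defined by $\dd u^\flat=\omega\,\dA$.

We will use the following classical facts \cite{Wol33}, \cite[Chapter 17]{Tay11}. Every admissible field is the initial value of a unique smooth solution, defined for all $t\ge0$. The flow $\Phi_t$ of this solution preserves the area, and $\omega(t)=\omega(0)\circ\Phi_t^{-1}$. The norm $\|u\|_{L^2}$ and the circulation of $u$ along each boundary component are constant in time.

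\subsection{Growth of the vorticity gradient}

Although the vorticity is only rearranged by the flow, its gradient can grow, at most doubly exponentially. Unbounded growth is expected to be typical; see \cite{Yud00} and the survey \cite{DE23}. However, the known examples of fast growth are special. The smooth solutions of Kiselev and \v{S}ver\'ak \cite{KS14} use both a symmetry and a boundary. For open sets of data, and for smooth solutions on closed surfaces, the best lower bounds we know of are superlinear \cite{Den09,JYZ25}. This leaves two questions.

\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} Can the vorticity gradient grow exponentially for all the initial data in a nonempty open set?
\item\label{Q2} Can the vorticity gradient of a smooth solution grow exponentially on a compact surface without boundary?
\end{enumerate}

We answer both questions positively, with growth in $L^1$ and hence in every $L^p$. Question \ref{Q2} is most often asked for the flat torus. That case is not covered here: our closed surfaces have genus at least two.

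\subsection{Rotation vectors and the main results}

Unless we say otherwise, $M$ now has genus one and nonempty boundary. The metric is arbitrary. The basic example is a flat torus from which finitely many smooth discs have been removed.

A \emph{potential flow} will mean an admissible field with zero vorticity and zero circulation along each boundary component. Proposition~\ref{prop:coordinates} provides coordinates in which potential flows follow straight lines. They are given by a smooth map
\[\Psi\colon M\to\T^2=\R^2/\Z^2\]
that collapses the boundary components to the points of a finite set $P$, and is a diffeomorphism from the interior of $M$ to $\T^2\setminus P$. We denote by $\tP\subset\R^2$ the preimage of $P$. We write $e(\theta)=(\cos\theta,\sin\theta)$ and $(a_1,a_2)^\perp=(-a_2,a_1)$.

\begin{definition}[Rotation vector]
The \emph{rotation vector} of an admissible field $u$ is its mean velocity $\int_M \dd\Psi(u)\,\dA\in\R^2$.
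\end{definition}

For each $a\in\R^2$ there is exactly one potential flow $H_a$ with rotation vector $a$. Every admissible field can therefore be written uniquely as $H_a+v$, where $v$ has zero rotation vector. Any smooth function is the vorticity of such a field $v$.

\begin{mainthm}[Open sets with exponential growth]\label{thm:open}
Let $M$ have genus one and nonempty boundary. Let $v_0$ be an admissible field with zero rotation vector, whose vorticity is not constant and does not change sign. Let $e(\theta_0)$ be a direction of irrational slope.

Then there exist a $C^2$-neighbourhood $\mathcal N$ of $v_0$ among the admissible fields with zero rotation vector, an open cone $\mathcal C\subset \R^2$ containing $e(\theta_0)$, and constants $A,c,\lambda>0$ with the following property. For every $v\in\mathcal N$ and every $a\in\mathcal C$ with $|a|>A$, the solution of \eqref{eq:euler} with initial velocity $H_a+v$ satisfies
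\begin{equation}\label{eq:growth}
\|\nabla\omega(t)\|_{L^1}\ge c\exp(\lambda t)\qquad\text{for all }t\ge0.
\end{equation}
\end{mainthm}

These initial velocities form a nonempty $C^2$-open set of admissible fields, which answers \ref{Q1}. The equation is invariant under $u(t)\mapsto\varepsilon u(\varepsilon t)$, so the theorem also applies to $H_{e(\theta_0)}+\varepsilon v_0$ for small $\varepsilon>0$. Thus open sets of data with exponential growth accumulate on every potential flow.

A reflection argument then answers \ref{Q2}.

\begin{mainthm}[Exponential growth on closed surfaces]\label{thm:closed}
Let $S$ be a closed oriented Riemannian surface with an orientation reversing isometric involution $\sigma$, whose fixed set cuts $S$ into two surfaces of genus one. Let $\omega_0\neq0$ be a smooth function that satisfies $\omega_0\circ\sigma=-\omega_0$ and is nonnegative on one of the two halves. Then there is a smooth solution of \eqref{eq:euler} on $S$, with initial vorticity $\omega_0$, that satisfies \eqref{eq:growth} for some $c,\lambda>0$.

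In particular, for every $g\ge2$, some closed hyperbolic surface of genus $g$ carries such a solution with real analytic initial velocity.
\end{mainthm}

\subsection{Tracking geodesics and their crossings}

Our strategy comes from the work of Garc\'ia-Sassi, Guih\'eneuf and Lessa \cite{GGL23} on homeomorphisms of hyperbolic surfaces. They replace the orbits that are typical for an invariant measure by the geodesics that track them, an idea with roots in \cite{Boy00,Les11}. They then prove that a transverse intersection of tracking geodesics implies positive entropy.

Their proofs use ergodic theorems and the forcing theory of \cite{LCT18}, and both tools require a single map to iterate. An Euler flow has no reason to be periodic in time, so we prove finite-time substitutes for the two steps.

Set $e_i=e(i\pi/2)$ for $i\in\Z$. We regard these four vectors as the letters of a free group of rank two, in which the inverse of $e_i$ is $e_{i+2}$. The \emph{grid} is the set $(\Z\times\R)\cup(\R\times\Z)$. The \emph{tiles} are the integer translates of $[0,1)^2$.

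\begin{definition}[Tracking geodesic]\label{def:tracking}
Let $Y$ be a compact path in $\R^2\setminus\Z^2$, and join its endpoints by segments to the centres of their tiles. The resulting path is homotopic in $\R^2\setminus\Z^2$ to a unique path made of steps $e_i$ and without backtracking. The reduced word $w(Y)$ that lists these steps is the \emph{tracking geodesic} of $Y$.
\end{definition}

This word is a geodesic in the tree dual to the lifted grid. It is also the cutting sequence of the hyperbolic geodesic segment homotopic to the extended path, in the square punctured torus. The word of a concatenation of paths is the product of their words.

\begin{definition}[Crossings]
A \emph{straight passage} in a reduced word $w$ is a pair of consecutive equal letters. It is either horizontal or vertical. List the straight passages of $w$ in order. The \emph{number of crossings} $\cro(w)$ is the number of times this list switches between horizontal and vertical.
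\end{definition}

A horizontal passage and a vertical one meet in the torus, so each switch gives a transverse self-intersection of the hyperbolic geodesic.

\begin{mainthm}[Crossings force stretching]\label{thm:stretch}
Let $(g_t)_{t\in[0,1]}$ be an isotopy of $\T^2$ that starts at the identity and fixes $0$. Let $\beta$ be the projection to $\T^2$ of an arc from $0$ to a point $\tilde y$, contained in the open disc of centre $0$ and radius $1/2$. Suppose that $g_1(\beta)$ is a $C^1$ arc. Let $w$ be the tracking geodesic of the lifted trajectory of $\tilde y$. If $\cro(w)\ge1$, then
\[\len g_1(\beta)\ge 2^{\cro(w)-2}.\]
\end{mainthm}

\subsection{Turning flows}

We next describe a class of time-dependent flows whose typical particles have many crossings.

\begin{definition}[Turning flow]
A smooth family $(u(t))_{t\ge0}$ of admissible fields is \emph{$\delta$-turning} if there is a smooth function $\theta$ such that, for all $t$,
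\[0<|\theta'(t)|\le\delta\qquad\text{and}\qquad \|u(t)-H_{e(\theta(t))}\|_{L^\infty}\le\delta.\]
We write $\Theta(t)=|\theta(t)-\theta(0)|$.
\end{definition}

\begin{definition}[Gate]\label{def:gate}
Let $e=e(\theta_0)$. A \emph{gate} of direction $\theta_0$ is a rectangle
\[B=\{q+se+ne^\perp \mid s_0\le s\le s_1,\ |n|\le\rho\}\]
of diameter less than $1/2$, where $q\in\tP$, $\rho>0$ and $s_0<s_1<0$, such that the longer rectangle $\{s_0\le s\le0,\ |n|\le\rho\}$ meets $\tP$ only at $q$. An arc \emph{crosses} $B$ if it is contained in $B$ and has one endpoint on each of the sides $n=\pm\rho$.
\end{definition}

A gate is thus a small rectangle placed upstream of an obstacle. By means of $\Psi$ we also view it as a subset of $M$, and each of its points has a lifted trajectory in $\R^2$.

\begin{mainthm}[Tracking geodesics of typical particles]\label{thm:typical}
Let $B$ be a gate of direction $\theta_0$, and let $\varepsilon>0$. There exist $\delta>0$ and $\Theta_0\ge4$ such that the following holds for every $\delta$-turning flow with $|\theta(0)-\theta_0|\le\delta$, and every $t$ with $\Theta(t)\ge\Theta_0$.

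There is a closed set $G_t\subset M$ with $\area(M\setminus G_t)\le\varepsilon$ such that every arc $b$ crossing $B$ contains a point $z\notin G_t$ for which
\[\cro\big(w((X-Z)|_{[0,t]})\big)\ge\frac{\Theta(t)}{4}\qquad\text{for all }x\in b\cap G_t.\]
Here $X$ and $Z$ are the lifted trajectories of $x$ and $z$.
\end{mainthm}

It remains to see that the solutions of Theorem~\ref{thm:open} are turning flows after a time change, and that $\Theta$ grows linearly. This is Proposition~\ref{prop:turning}. In physical terms, a vorticity of one sign imposes a net circulation around the obstacles, and the resulting lift force keeps deflecting the mean flow.

\subsection{Earlier work}

\subsubsection{Domains with boundary}
Unbounded growth at the boundary goes back to Yudovich (see \cite{Yud00}) and Nadirashvili \cite{Nad91}. Kiselev and \v{S}ver\'ak \cite{KS14} obtained double exponential growth of $\|\nabla\omega\|_{L^\infty}$ in the disc, for certain odd vorticities. Their rate is faster than ours, but it concerns the uniform norm and symmetric data.

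\subsubsection{Closed surfaces}
On the flat torus, Denisov \cite{Den09} constructed smooth solutions with superlinear growth. Zlato\v{s} \cite{Zla15} obtained exponential growth of the gradient for vorticities that are $C^{1,\alpha}$ but not $C^2$, and of the Hessian for smooth ones. These constructions use symmetries, as does Theorem~\ref{thm:closed}.

\subsubsection{Open sets of data}
Drivas, Elgindi and Jeong \cite{DEJ24} proved that twisting persists near stable steady flows, and deduced generic loss of smoothness near certain stable steady flows. Jeong, Yao and Zhou \cite{JYZ25} obtained superlinear growth for an open set of smooth data on the flat torus. These results work near a steady flow, whose particle dynamics is integrable. Our solutions stay near a circle of steady flows and keep moving along it.

\subsubsection{Stirring}
Boyland, Aref and Stremler \cite{BAS00} observed that rods moved along a pseudo-Anosov braid stretch material lines exponentially. Boyland \cite{Boy13} deduced exponential growth of the vorticity gradient for Euler flows stirred in this way. This is the closest antecedent of our mechanism. There the motion of the boundary is imposed from outside, whereas here the domain is fixed and there is no forcing. The use of fluid particles as rods appears in \cite{GTF06}.

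Theorem~\ref{thm:stretch} is related to Kra's theorem on point-pushing maps \cite{Kra81} and to Dowdall's bounds on their dilatation \cite{Dow11}. Dowdall's general lower bound is a power of the self-intersection number. We get an exponential bound by counting only successive crossings.

\subsubsection{Other borrowed tools}
The coupling between the vorticity and the harmonic part of an Euler flow is known; see for instance \cite{YNWWC23}. The injectivity of $\Psi$ is a variant of the univalence theorems for periodic harmonic maps \cite{AN01}. The turning number of Section~\ref{sec:typical} is a counting quasimorphism in the spirit of \cite{Bro81}. Evaluating a quasimorphism along typical trajectories is an idea of \cite{GG04}, and it was related to entropy in \cite{BM19}. The point $z$ of Theorem~\ref{thm:typical} is found by Wa\.zewski's method \cite{Waz47}. We prove the versions of these tools that we need.

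\subsection{Some open questions}

\begin{enumerate}[label=\Alph*)]
\item Is there an open set of data with exponential growth on the flat torus, the sphere or a planar domain? Our mechanism is absent there, because the mean flow is either constant or does not exist.
\item Can the symmetry be removed from Theorem~\ref{thm:closed}? On a closed surface the vorticity has zero mean, and we use the symmetry to keep its two signs apart.
\item Does Theorem~\ref{thm:open} extend to all surfaces with boundary and genus at least two?
\item Our rate $\lambda$ does not depend on $|a|$. How does the true rate behave as $|a|\to\infty$?
\end{enumerate}

\subsection{Organization of the paper}

Section~\ref{sec:stretch} is purely topological and proves Theorem~\ref{thm:stretch}. Section~\ref{sec:coordinates} constructs $\Psi$. Theorem~\ref{thm:typical} is proved in Section~\ref{sec:typical}. The Euler equation enters only in Section~\ref{sec:euler}, where we prove Theorems~\ref{thm:open} and~\ref{thm:closed}.

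\section{Crossings and stretching --- proof of Theorem~\ref{thm:stretch}}\label{sec:stretch}

We push a marked point along its tracking geodesic, one letter at a time, and count the strands of a curve that it drags along.

\subsection{Taut curves}

The grid projects to two loops of $\T^2$ based at $0$. With $0$ removed, we call them the \emph{walls}. Cutting along them gives a square $Q$.

Let $y$ be a marked point in the interior of $Q$. Let $\gamma\subset\T^2\setminus\{0,y\}$ be a smooth simple closed curve that is contractible in $\T^2$, meets the walls, and is transverse to them. The walls cut $\gamma$ into arcs of $Q$, which we call \emph{chords}. A chord is \emph{horizontal} if it joins the left and right sides, and \emph{vertical} if it joins the top and bottom sides.

A chord with both ends on the same side cuts off a half-disc along that side. It is a \emph{hook} on that side if the half-disc contains $y$. We say that $\gamma$ is \emph{taut} if all the chords with both ends on the same side are hooks. We denote by $m$, $n_h$ and $n_v$ the numbers of hooks, horizontal chords and vertical chords.

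Lift $\gamma$ to a closed curve of $\R^2$, and list in cyclic order the abscissae of its intersections with the vertical lines of the grid. Let $\var_h(\gamma)$ be the total variation of this cyclic sequence. Define $\var_v(\gamma)$ in the same way, using ordinates and horizontal lines. Then
\begin{equation}\label{eq:var}
\var_h(\gamma)\ge n_h\qquad\text{and}\qquad\var_v(\gamma)\ge n_v.
\end{equation}

\begin{lemma}[Taut curves bound length]\label{lem:length}
If $\gamma$ is taut, then every loop $\gamma'$ freely homotopic to $\gamma$ in $\T^2\setminus\{0,y\}$ has length at least $\max(\var_h(\gamma),\var_v(\gamma))$.
\end{lemma}

\begin{proof}
In the universal cover of $\T^2\setminus\{0,y\}$, the walls lift to pairwise disjoint lines, each of which separates. Consider a lift of $\gamma$. Two consecutive intersections with these lines can lie on the same line only if the chord between them can be homotoped into a side of $Q$ within $Q\setminus\{y\}$. Tautness excludes this. The lift therefore crosses a sequence $(L_i)_{i\in\Z}$ of distinct lines, each of which separates the earlier ones from the later ones. The deck transformation associated with $\gamma$ sends $L_i$ to $L_{i+p}$, where $p$ is the number of chords.

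The corresponding lift of $\gamma'$ is invariant under the same deck transformation, so it also meets all the $L_i$. Its first hitting times increase with $i$, and those of $L_0$ and $L_p$ differ by one period. Now project to $\R^2$. The abscissa is constant on each line $L_i$ that covers the vertical wall, so the abscissa varies by at least $\var_h(\gamma)$ along one period of $\gamma'$. The same argument applies to the ordinate.
\end{proof}

\subsection{Pushing the marked point across a wall}

\begin{lemma}[One move]\label{lem:move}
Let $\gamma$ be taut. Let $E$ be a side of $Q$ that carries no hook, and let $E'$ be the opposite side. Let $\mathcal S$ be the set of chords that have no end on $E$ and separate $y$ from $E$.

There is an isotopy of $\T^2$ fixing $0$, along which the marked point crosses the walls exactly once, leaving $Q$ through $E$. It takes $(\gamma,y)$ to a taut pair $(\gamma',y')$ with the following properties.
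\begin{enumerate}
\item Each chord of $\mathcal S$ is replaced by two chords, which join its two ends to $E$, and by one hook on $E'$. The other chords are unchanged.
\item These are the only hooks of $\gamma'$, and $y'$ can be joined to $E'$ by an arc that meets no other chord.
\item Neither $\var_h$ nor $\var_v$ decreases.
\end{enumerate}
\end{lemma}

\begin{proof}
The chords cut $Q$ into regions whose adjacency graph is a tree. The regions that touch $E$ form a subtree. The shortest path from the region of $y$ to this subtree crosses exactly the chords of $\mathcal S$. So there is an embedded arc from $y$ to $E$ that crosses each chord of $\mathcal S$ once and meets no other chord.

Extend this arc slightly across the wall, to a point $y'$ close to $E'$. Push $y$ to $y'$ by a finger move supported in a thin neighbourhood of the arc. Each chord of $\mathcal S$ is dragged through $E$ and turns around $y'$, which gives (1).

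The chords ending on $E$ that were just created have their other end on another side. Every hook of $\gamma$ lay on a side other than $E$, so it belonged to $\mathcal S$. The new hooks are therefore the only chords of $\gamma'$ with both ends on the same side. This gives tautness and (2).

Finally, the move inserts new intersections with the grid and keeps the old ones in the same cyclic order, which gives (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stretch}]
Let $y$ be the projection of $\tilde y$. We may assume that $y$ and $g_1(y)$ are not on the walls. Indeed, we can move them slightly into their tiles by $C^1$-small isotopies fixing $0$, added at the two ends of $(g_t)$. This preserves $w$, and changes the length by a factor arbitrarily close to $1$.

Let $\gamma_0$ be a round circle centred at $0$, of radius less than $1/2$, that encloses $\beta$. Its four chords cut off the four corners of $Q$, so it is taut and has no hook. Apply Lemma~\ref{lem:move} once for each letter of $w$, with $E$ the side towards which the letter points. This is possible because $w$ is reduced: after each move the hooks lie on the side of entry, and the next letter points to another side. Finish with an isotopy supported in the interior of $Q$ that takes the marked point to $g_1(y)$. Let $\gamma_1$ be the resulting taut curve.

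The isotopy just constructed and the isotopy $(g_t)$ move $y$ along homotopic paths of $\T^2\setminus\{0\}$. By the homotopy lifting property of evaluation at $y$, which underlies the Birman exact sequence \cite[Section 4.2]{FM12}, their final maps are isotopic relative to $\{0,y\}$. So $\gamma_1$ is homotopic to $g_1(\gamma_0)$ in $\T^2\setminus\{0,g_1(y)\}$. The curve $g_1(\gamma_0)$ bounds a disc containing $g_1(\beta)$, so it is homotopic to the boundary of a thin neighbourhood of this arc. Lemma~\ref{lem:length} gives
\begin{equation}\label{eq:lenvar}
2\len g_1(\beta)\ge\max\big(\var_h(\gamma_1),\var_v(\gamma_1)\big).
\end{equation}

We now count chords, using two consequences of Lemma~\ref{lem:move}.
\begin{enumerate}[label=(\alph*)]
\item The numbers $m$, $m+n_h$ and $m+n_v$ never decrease. Indeed, each hook produces a new hook, and each horizontal or vertical chord either survives or produces a new hook.
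\item At the second letter of a horizontal straight passage, the new values satisfy
\[n_h'\ge n_h+2m\qquad\text{and}\qquad m'\ge m+n_v.\]
Indeed, the marked point leaves through the side opposite to its side of entry. So each hook produces two horizontal chords, and the old horizontal chords survive. By property (2) of the previous move, each vertical chord separates the marked point from the exit side. The symmetric statement holds for vertical passages.
\end{enumerate}

Let $N=\cro(w)$, and choose successive straight passages $p_0,\dots,p_N$ of alternating types. Let $m_j$ be the number of hooks just after the second letter of $p_j$.

We claim that $m_0\ge1$. Otherwise, by (a), no chord has been moved up to that moment. The curve is then still $\gamma_0$, and the marked point has remained in the disc that it bounds. But this disc consists of the four corner regions, and none of them touches two opposite sides of $Q$. This is incompatible with the straight passage $p_0$.

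Let $1\le j<N$, and suppose for instance that $p_j$ is horizontal. Just before its second letter there are at least $m_{j-1}$ hooks. By (b), just after it we have $m+n_h\ge m_j+2m_{j-1}$. By (a) this inequality persists. Applying (b) to the vertical passage $p_{j+1}$, we get
\[m_{j+1}\ge m_j+2m_{j-1}.\]
Since $m_1\ge m_0\ge1$, it follows that $m_j\ge2^{j-1}$ for all $j$. Just after $p_N$, one of $n_h$ and $n_v$ is at least $2m_{N-1}\ge2^{N-1}$. By \eqref{eq:var} and Lemma~\ref{lem:move}(3), the right side of \eqref{eq:lenvar} is at least $2^{N-1}$.
\end{proof}

\section{Harmonic coordinates}\label{sec:coordinates}

Let $C_1,\dots,C_k$ be the boundary components of $M$. We call a smooth $1$-form \emph{relative} if it is closed and its pullback to $\partial M$ vanishes. The map $u\mapsto\iota_u\dA$ is a pointwise isometric bijection from admissible fields to relative forms. An exact form $\dd\psi$ is relative exactly when $\psi$ is locally constant on $\partial M$. By Stokes' formula,
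\begin{equation}\label{eq:stokes}
\int_M\xi\wedge\dd\psi=0\quad\text{for every relative form $\xi$ and every smooth function $\psi$.}
\end{equation}

Consider the harmonic functions $\varphi$ that are locally constant on $\partial M$, modulo constants. They form a space of dimension $k-1$, and satisfy $\int_M|\dd\varphi|^2\dA=\sum_j\varphi(C_j)\int_{C_j}*\dd\varphi$. Hence
\begin{equation}\label{eq:iso}
\varphi\longmapsto\Big(\int_{C_j}*\dd\varphi\Big)_{1\le j\le k}
\end{equation}
is an isomorphism onto the space of vectors of $\R^k$ with zero sum.

Cap the boundary of $M$ with discs. On the resulting torus, choose closed forms $\zeta_1,\zeta_2$ that vanish near the caps, represent a basis of the integral cohomology, and satisfy $\int\zeta_1\wedge\zeta_2=1$. We correct $\zeta_i$ by exact relative forms, first by solving a Dirichlet problem and then by using \eqref{eq:iso}. This gives relative forms $\xi_1,\xi_2$ on $M$, with integer periods, such that
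\begin{equation}\label{eq:xi}
\dd{*\xi_i}=0,\qquad\int_{C_j}*\xi_i=0,\qquad\int_M\xi_1\wedge\xi_2=1.
\end{equation}
Define $\Psi\colon M\to\T^2$, the function $J$ and the fields $H_a$ by
\[\dd\Psi=(\xi_1,\xi_2),\qquad\xi_1\wedge\xi_2=J\,\dA,\qquad\iota_{H_a}\dA=a_1\xi_2-a_2\xi_1.\]
By \eqref{eq:xi}, each $H_a$ is a potential flow. The map $\Psi$ is constant on each $C_j$, and we set $P=\Psi(\partial M)$.

\begin{proposition}\label{prop:coordinates}
The following properties hold.
\begin{enumerate}
\item The function $J$ is positive in the interior of $M$. The map $\Psi$ is a diffeomorphism from this interior to $\T^2\setminus P$, and sends the $C_j$ to distinct points.
\item We have $\dd\Psi(H_a)=Ja$. In particular, $H_a$ has rotation vector $a$.
\item Let $v$ be an admissible field with zero rotation vector, vorticity $\omega$ and boundary circulations $\Gamma_j$. Then $v$ is $L^2$-orthogonal to all the $H_a$, and
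\[\|v\|_{L^\infty}\le C\Big(\|\omega\|_{L^\infty}+\sum_j|\Gamma_j|\Big),\]
where $C$ depends only on $M$. In particular, the $H_a$ are the only potential flows.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\xi$ be a nonzero real linear combination of $\xi_1$ and $\xi_2$. By Schwarz reflection, the holomorphic form $\xi+\mathrm{i}{*\xi}$ extends to the double of $M$. This is a closed Riemann surface of genus $k+1$, so the extension has $2k$ zeros counted with multiplicity. The pullback of $*\xi$ to $C_j$ has zero integral, so it vanishes at two points at least. The pullback of $\xi$ vanishes identically, so these points are zeros of the holomorphic form. This accounts for all $2k$ zeros, and $\xi$ has no zero in the interior. Hence $J$ does not vanish there, and it is positive by \eqref{eq:xi}.

Over $\T^2\setminus P$, the map $\Psi$ is a proper local diffeomorphism, hence a covering. Its number of sheets is $\int_M J\,\dA=1$. No interior point $x$ is sent to a point $\Psi(C_j)$. Otherwise some points of $\T^2\setminus P$ would have one preimage near $x$ and another near $C_j$. So $\Psi$ is a diffeomorphism from the interior to $\T^2\setminus P$. Counting ends shows that $P$ has $k$ points.

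(2) This follows from the identity $\xi(u)\,\dA=\xi\wedge\iota_u\dA$.

(3) The form $\iota_v\dA$ has zero periods on the boundary, so it equals $a_1\xi_2-a_2\xi_1+\dd\psi$ for some $a$ and some $\psi$ locally constant on $\partial M$. By \eqref{eq:stokes}, $a$ is the rotation vector of $v$, so $a=0$. Orthogonality follows from
\[\int_M\dd\psi\wedge*\xi_i=\sum_j\psi(C_j)\int_{C_j}*\xi_i=0.\]
Write $\psi=\psi_0+\varphi$, where $\psi_0$ vanishes on $\partial M$ and $\varphi$ is harmonic. Since $|\Delta\psi_0|=|\omega|$, the $W^{2,p}$ estimate for the Dirichlet problem with $p>2$ gives $\|\psi_0\|_{C^1}\le C\|\omega\|_{L^\infty}$. The integrals of $*\dd\varphi$ along the $C_j$ are then bounded by $|\Gamma_j|+C\|\omega\|_{L^\infty}$. The isomorphism \eqref{eq:iso} gives the required bound on $\dd\varphi$.
\end{proof}

By (1), the flow of any family of admissible fields induces an isotopy of $\T^2$ by homeomorphisms that fix $P$.

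\section{Typical particles of a turning flow --- proof of Theorem~\ref{thm:typical}}\label{sec:typical}

Let $j$ be the function $J\circ\Psi^{-1}$, lifted to $\R^2\setminus\tP$. It is bounded. For small $r>0$, let $j_r>0$ be its minimum on the set of points at distance at least $r$ from $\tP$. In a $\delta$-turning flow, the lifted trajectory $X$ of an interior point satisfies
\begin{equation}\label{eq:motion}
\big|X'(t)-j(X(t))\,e(\theta(t))\big|\le C_0\delta,\qquad\text{where } C_0=\|\dd\Psi\|_{L^\infty}.
\end{equation}
The only quantitative information we use is this inequality and the preservation of area. After a reflection of the plane in a coordinate axis, we may therefore assume that $\theta$ is increasing.

\subsection{Particles do not move backwards}

\begin{lemma}\label{lem:monotone}
The following holds if $\delta$ is small enough. Let $f_i=(e_i+e_{i+1})/\sqrt2$, and suppose that $\theta$ takes values in $[i\pi/2,(i+1)\pi/2]$ on an interval $[t',t'']$. Then every trajectory satisfies
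\[f_i\cdot\big(X(t'')-X(t')\big)\ge-\tfrac1{10}.\]
\end{lemma}

\begin{proof}
Let $d\le1$ be the minimal distance between two points of $\tP$. Consider the closed discs of radius $d/20$ centred at these points. If $C_0\delta\le j_{d/20}/10$, then \eqref{eq:motion} gives $f_i\cdot X'\ge|X'|/2$ outside the discs.

Take the first disc that $X|_{[t',t'']}$ meets. Between the first and the last visit to this disc, $f_i\cdot X$ decreases by at most $d/10$. Repeat this with the next disc met after that last visit, and so on. Each transfer from one disc to the next has length at least $9d/10$, so it increases $f_i\cdot X$ by more than $d/10$. The initial and final pieces do not decrease it. The total decrease is therefore at most $d/10$.
\end{proof}

\subsection{A trapped particle}

\begin{lemma}\label{lem:trapped}
Let $B$ be a gate, with the notation of Definition~\ref{def:gate}. For every small enough $r>0$ there exist $t_*>0$ and $\delta_*>0$ with the following property. For every $\delta$-turning flow with $|\theta(0)-\theta_0|\le\delta\le\delta_*$, each arc crossing $B$ contains a point whose trajectory $Z$ satisfies
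\[|Z(t)-q|\le4r\qquad\text{for all }t\ge t_*.\]
\end{lemma}

\begin{proof}
Take $r$ so small that $3r<\rho$, that $2r<|s_1|$, and that the other points of $\tP$ are at distance at least $5r$ from $q$. Require also that they are at distance at least $2r$ from the rectangle $\{s_0-r\le s\le2r,\ |n|\le3r\}$. Set $t_*=2|s_0|/j_r$.

From now on, $(s,n)$ denotes the coordinates of $X(t)-q$ in the moving frame $(e(\theta(t)),e(\theta(t))^\perp)$. On bounded sets, \eqref{eq:motion} gives $s'=j+O(\delta)$ and $n'=O(\delta)$. In these coordinates, define
\begin{gather*}
U=\{s_0-r\le s\le-r,\ |n|\le3r\},\qquad V=\{-r\le s\le2r,\ |n|\le3r\},\\
K=\{|s|<r,\ |n|<r\}.
\end{gather*}
The set $V$ lies within $4r$ of $q$, so $V\setminus K$ is at distance at least $r$ from $\tP$ at all times. For small $\delta$, the same is true of $U$ during $[0,t_*]$. So, for small $\delta$, the inequalities
\begin{equation}\label{eq:slope}
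s'\ge\frac{j_r}2\qquad\text{and}\qquad|n'|\le\frac{r}{2(|s_0|+3r)}\,s'
\end{equation}
hold in $V\setminus K$ at all times, and in $U$ during $[0,t_*]$.

For small $\delta$, an arc crossing $B$ contains a subarc $b'$ that lies in $U\cap\{|n|\le2r\}$ at time $0$, and whose endpoints have $n=2r$ and $n=-2r$. By \eqref{eq:slope}, each particle of $b'$ enters $V$ by time $t_*$. It cannot leave $V$ through the side $s=-r$. Its coordinate $n$ changes by at most $r/2$ before its first visit to $K$, and by at most $r/2$ during each later excursion in $V\setminus K$. So it cannot leave through the sides $|n|=3r$ either. Thus it either stays in $V$ forever, or leaves it at some time $T$ through the side $s=2r$.

Suppose that all the particles of $b'$ leave $V$. The exit is transverse, so $T$ is continuous on $b'$. No trajectory passes through $q$. We can therefore follow continuously the polar angle of $(s,n)$, starting in $(\pi/2,3\pi/2)$. At time $T$ this angle belongs to $2\pi\ell+(-\pi/2,\pi/2)$ for some integer $\ell$, and $\ell$ is constant on $b'$ by continuity.

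The two endpoints of $b'$ keep $|n|\ge3r/2$ until they exit. The one with $n>0$ has $\ell=0$, and the one with $n<0$ has $\ell=1$. This contradiction shows that some particle stays in $V$ forever.
\end{proof}

\subsection{The turning number of a geodesic}

Crossings created during one period of time could be cancelled later. To control this we use a signed count.

\begin{definition}[Turning number]
A \emph{run} of a reduced word $w$ is a maximal block of equal letters that has length at least $3$. If the successive runs of $w$ have letters $d_1,\dots,d_p$, the \emph{turning number} of $w$ is
\[\turn(w)=\sum_{i=1}^{p-1}\det(d_i,d_{i+1}).\]
\end{definition}

Each nonzero term is a switch between a horizontal run and a vertical one, so
\begin{equation}\label{eq:crturn}
\cro(w)\ge|\turn(w)|.
\end{equation}

\begin{lemma}\label{lem:qm}
For all $w_1,w_2$ in the free group, $|\turn(w_1w_2)-\turn(w_1)-\turn(w_2)|\le6$.
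\end{lemma}

\begin{proof}
Suppose first that there is no cancellation in $w_1w_2$. Up to immediate repetitions, which contribute nothing, the list of runs of $w_1w_2$ is the list of $w_1$, then at most one new run, then the list of $w_2$. The error is therefore at most $2$. In general, write $w_1=xy$ and $w_2=y^{-1}z$, where $xy$, $y^{-1}z$ and $xz$ have no cancellation. Apply the first case three times, and use $\turn(y^{-1})=-\turn(y)$.
\end{proof}

\begin{lemma}[Runs are travelled]\label{lem:runs}
If $w(Y)$ contains three consecutive letters equal to $d$, then there are times $t'<t''$ such that
\[d\cdot(Y(t'')-Y(t'))=2\qquad\text{and}\qquad|d^\perp\cdot(Y(t'')-Y(t'))|\le1.\]
The intervals $[t',t'']$ can be taken disjoint for distinct runs.
\end{lemma}

\begin{proof}
In the universal cover of $\R^2\setminus\Z^2$, the letters of $w(Y)$ correspond to the lifted grid edges that separate the initial tile from the final one. The lift of $Y$ meets all of them, with increasing first hitting times. For three consecutive letters $d$, the first and third edges project to unit segments perpendicular to $d$ that differ by the translation $2d$.
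\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem~\ref{thm:typical}]
\textbf{Choice of constants.}
For $\eta>0$, let $W_\eta\subset M$ be the preimage under $\Psi$ of the open $\eta$-neighbourhood of the horizontal and vertical circles through the points of $P$. The area of $W_\eta$ tends to $0$ with $\eta$. Fix $\eta$ such that
\[\area(W_\eta)\le\varepsilon/56,\]
and set $L=20/j_{\eta/2}$. Fix $r$ as in Lemma~\ref{lem:trapped}, with $4r<\min(\eta/2,1/10)$, and let $t_*$ be given by that lemma. We take $\delta\le1$ small in terms of these constants. In particular, Lemmas~\ref{lem:monotone} and~\ref{lem:trapped} apply, and $\pi/(2\delta)\ge L$.

Fix $t$ with $\Theta(t)$ large. Let $t_{i_0}<\dots<t_{i_0+N}$ be the times in $[t_*,t]$ at which $\theta$ is a multiple of $\pi/2$, numbered so that $\theta(t_i)=i\pi/2$. Then
\begin{equation}\label{eq:N}
N\ge\frac2\pi\big(\Theta(t)-t_*\big)-2.
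\end{equation}
We call the intervals $[t_i,t_{i+1}]$ \emph{quarters}. Each has length at least $L$.

\medskip
\textbf{Typical particles.}
Say that a point $x\in M$ is \emph{bad} at $t_i$ if $\Phi_{t_i}(x)\in W_\eta$, and \emph{good} otherwise. Let $\nu(x)$ be the number of times $t_i$ at which $x$ is bad, and set
\[G_t=\{x\in M\mid\nu(x)\le(N+1)/56\}.\]
This set is closed. Since the flow preserves the area, $\int_M\nu\,\dA\le(N+1)\varepsilon/56$. Markov's inequality gives $\area(M\setminus G_t)\le\varepsilon$.

Suppose that $x$ is good at $t_i$. At times within $L$ of $t_i$, inequality \eqref{eq:motion} gives $X'=j(X)e_i+O(\delta(1+L))$. For small $\delta$, the trajectory therefore stays at distance at least $\eta/2$ from the lines parallel to $e_i$ through $\tP$. It follows that $e_i\cdot X'\ge j_{\eta/2}/2$. So $X$ advances by at least $10$ in the direction $e_i$ during $[t_i,t_i+L]$, and also during $[t_i-L,t_i]$ if $t_i\ge L$.

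Let $b$ be an arc crossing $B$, and let $z\in b$ be the point given by Lemma~\ref{lem:trapped}. It stays within $4r$ of $q$ after time $t_*$, so it is bad at every $t_i$, and $z\notin G_t$. Let $x\in b\cap G_t$ and set $Y=X-Z$. The points $x$ and $z$ are distinct interior points of $M$, so $Y$ avoids $\Z^2$. For an interval $I$, write $w_I=w(Y|_I)$.

\medskip
\textbf{Arbitrary quarters.}
Let $I\subset[t_*,t]$ be an interval on which $\theta$ takes values in $[i\pi/2,(i+1)\pi/2]$. For $t'<t''$ in $I$, Lemma~\ref{lem:monotone} gives
\[f_i\cdot(Y(t'')-Y(t'))\ge-\tfrac1{10}-8r\ge-\tfrac3{10}.\]
By Lemma~\ref{lem:runs}, a run of $w_I$ with letter $-e_i$ or $-e_{i+1}$ would give an increment at most $-1/\sqrt2$. Hence
\begin{equation}\label{eq:types}
\text{every run of $w_I$ has letter $e_i$ or $e_{i+1}$.}
\end{equation}
The nonzero terms of $\turn(w_I)$ then alternate in sign, so $|\turn(w_I)|\le1$.

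\medskip
\textbf{Good quarters.}
Call a quarter \emph{good} if $x$ is good at both of its endpoints, and let $I=[t_i,t_{i+1}]$ be such a quarter. Since $|Z-q|\le4r<\eta/2$, during $[t_i,t_i+L]$ the path $Y$ stays strictly between two consecutive grid lines parallel to $e_i$. It advances by at least $9$, so its word on this interval is a power of $e_i$ with exponent at least $8$. By \eqref{eq:types} applied to $[t_i+L,t_{i+1}]$, at most two of these letters are cancelled in $w_I$. So $w_I$ begins with a run with letter $e_i$. In the same way, it ends with a run with letter $e_{i+1}$. With \eqref{eq:types}, this gives $\turn(w_I)=1$.

The words of two consecutive good quarters are multiplied without cancellation, since the last run of the first merges with the first run of the second. The word of $n$ consecutive good quarters therefore has turning number exactly $n$.

\medskip
\textbf{Conclusion.}
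Write $\nu=\nu(x)$. At most $2\nu$ quarters are not good. Cut $[0,t]$ into the following pieces:
\begin{itemize}
\item the maximal blocks of consecutive good quarters, of which there are at most $2\nu+1$;
\item the remaining quarters;
\item the intervals $[0,t_*]$, $[t_*,t_{i_0}]$ and $[t_{i_0+N},t]$.
\end{itemize}
There are at most $4\nu+4$ pieces. The speed of $Y$ is bounded in terms of $M$, so Lemma~\ref{lem:runs} gives $|\turn(w_{[0,t_*]})|\le Ct_*$. By Lemma~\ref{lem:qm},
\begin{align*}
\turn(w_{[0,t]})&\ge(N-2\nu)-2\nu-2-Ct_*-6(4\nu+3)\\
&=N-28\nu-20-Ct_*\ \ge\ \frac N2-21-Ct_*.
\end{align*}
By \eqref{eq:crturn} and \eqref{eq:N}, we get $\cro(w_{[0,t]})\ge\Theta(t)/\pi-C'$, where $C'$ depends only on $M$, $B$ and $\varepsilon$. This is at least $\Theta(t)/4$ if $\Theta_0$ is large enough.
\end{proof}

\section{Euler flows --- proof of Theorems~\ref{thm:open} and~\ref{thm:closed}}\label{sec:euler}

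\subsection{The rotation vector turns}

Write a solution of \eqref{eq:euler} as $u(t)=H_{a(t)}+v(t)$, where $a(t)$ is its rotation vector. Set
\[\mu(t)=\int_M\omega(t)J\,\dA.\]
The vorticity and the boundary circulations of $v(t)$ are those of $u(t)$. By the conservation laws and Proposition~\ref{prop:coordinates}(3), there is a constant $K$ such that
\begin{equation}\label{eq:K}
\|\omega(t)\|_{L^\infty}\le K\qquad\text{and}\qquad\|v(t)\|_{L^\infty}\le K\qquad\text{for all }t\ge0.
\end{equation}
This constant depends only on $M$ and on a bound for $\|v(0)\|_{C^1}$. It does not depend on $a(0)$.

\begin{proposition}\label{prop:turning}
There are constants $c_1,C_1>0$, depending only on $M$, with the following property. Suppose that $|\mu(t)|\ge\kappa>0$ for all $t\ge0$, and that $|a(0)|$ is large enough in terms of $M$, $K$ and $\kappa$. Then $a(t)=|a(t)|\,e(\theta(t))$ for a smooth function $\theta$, and for all $t\ge0$,
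\[|a(t)|\ge c_1|a(0)|\qquad\text{and}\qquad c_1\kappa\le|\theta'(t)|\le C_1K.\]
\end{proposition}

\begin{proof}
Let $D$ be the positive definite matrix defined by $Da\cdot b=\langle H_a,H_b\rangle_{L^2}$. By orthogonality, the conserved energy equals $Da\cdot a+\|v\|_{L^2}^2$. The second term lies between $0$ and $K^2\area(M)$, which gives the lower bound on $|a(t)|$.

In terms of $1$-forms, equation \eqref{eq:euler} reads
\[\partial_tu^\flat+\omega\,\iota_u\dA=-\dd\big(p+\tfrac12|u|^2\big).\]
Evaluate this on $H_b$ and integrate over $M$. The right side contributes $0$, because $H_b$ is admissible. By Proposition~\ref{prop:coordinates}(2),
\[(\iota_{H_a}\dA)(H_b)=(a_1\xi_2-a_2\xi_1)(H_b)=J\,a^\perp\cdot b.\]
We obtain
\[Da'\cdot b=-\mu\,a^\perp\cdot b-\int_M\omega\,(\iota_v\dA)(H_b)\,\dA\qquad\text{for all }b\in\R^2.\]
By \eqref{eq:K}, this gives $a'=-\mu D^{-1}a^\perp+O(K^2)$, and hence
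\[\theta'=\frac{a^\perp\cdot a'}{|a|^2}=-\mu\,\frac{a^\perp\cdot D^{-1}a^\perp}{|a|^2}+O\Big(\frac{K^2}{|a|}\Big).\]
The fraction multiplying $\mu$ lies between two positive constants. Moreover $\kappa\le|\mu|\le K$, since $J\ge0$ and $\int_MJ\,\dA=1$. The bounds on $\theta'$ follow when $|a(0)|$ is large.
\end{proof}

The sign assumption of Theorem~\ref{thm:open} is used only to bound $\mu$ away from zero.

\begin{lemma}\label{lem:sign}
Let $\omega_0\ne0$ be a continuous function that does not change sign. There is $\kappa>0$ such that every solution with $\|\omega(0)-\omega_0\|_{L^\infty}\le\kappa$ satisfies $|\mu(t)|\ge\kappa$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Suppose for instance that $\omega_0\ge0$. Choose $h>0$ such that $\{\omega_0\ge h\}$ has area $\alpha>0$. Since $J>0$ in the interior, there is $h'>0$ such that $\{J<h'\}$ has area at most $\alpha/2$. The flow preserves the area, so
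\[\int_M(\omega_0\circ\Phi_t^{-1})J\,\dA\ge hh'\alpha/2.\]
This integral differs from $\mu(t)$ by at most $\|\omega(0)-\omega_0\|_{L^\infty}$. We can therefore take $\kappa=hh'\alpha/4$.
\end{proof}

\subsection{Tori with holes}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Let $\omega_0$ be the vorticity of $v_0$, and let $e=e(\theta_0)$. By means of $\Psi$, we also view $\omega_0$ as a periodic function on $\R^2\setminus\tP$.

\medskip
\textbf{Choice of a gate.}
All but countably many lines of direction $e$ avoid $\tP$, and each of them is dense modulo $\Z^2$. Since $\omega_0$ is not constant, the open set $\{\partial_e\omega_0\ne0\}$ is not empty. Half-lines of direction $-e$ issuing from $\tP$ are also dense modulo $\Z^2$. So this open set contains a point $x_0$ such that the half-line $x_0+\R_+e$ meets $\tP$. Let $q$ be the first point of $\tP$ on it.

Choose a short segment of direction $e$ centred at $x_0$, on which $\partial_e\omega_0\neq0$, and thicken it by a much smaller amount $\rho$. We obtain a gate $B$ on which $\partial_e\omega_0\neq 0$. There is also a nondegenerate compact interval $I$ that strictly separates the values of $\omega_0$ on the side $s=s_0$ from its values on the side $s=s_1$.

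Take $\mathcal N$ bounded in $C^2$, and so small that these two properties hold for the vorticity $\omega(0)$ of every $v\in\mathcal N$. Require also that $\|\omega(0)-\omega_0\|_{L^\infty}\le\kappa$, with $\kappa$ given by Lemma~\ref{lem:sign}. For each $h\in I$, the set
\[b_h=B\cap\{\omega(0)=h\}\]
is a smooth graph over $n\in[-\rho,\rho]$, hence an arc crossing $B$. Its length in $M$ is at least $2\rho/C_0$. Let $C_2$ be a bound for $\|\nabla\omega(0)\|_{L^\infty}$ on $\mathcal N$. By the coarea formula, for every measurable set $I'\subset I$,
\begin{equation}\label{eq:coarea}
\area\Big(\bigcup_{h\in I'}b_h\Big)\ge\frac{2\rho}{C_0C_2}\,|I'|.
\end{equation}
Apply Theorem~\ref{thm:typical} to $B$ with $\varepsilon=\rho|I|/(C_0C_2)$. It gives constants $\delta$ and $\Theta_0$. Let $\mathcal C$ be the cone of vectors that make an angle less than $\delta$ with $e$.

\medskip
\textbf{The solution is a turning flow.}
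The constants $K$ and $\kappa$ are uniform on $\mathcal N$, so Proposition~\ref{prop:turning} applies when $A$ is large. Introduce the new time $\tau(t)=\int_0^t|a|$, which ranges over $[0,\infty)$. In this time, the same flow maps are generated by
\[\frac u{|a|}=H_{e(\theta)}+\frac v{|a|}.\]
We have $\|v\|_{L^\infty}/|a|\le K/(c_1A)$ and $0<|\dd\theta/\dd\tau|\le C_1K/(c_1A)$. For large $A$ this is therefore a $\delta$-turning flow. Since $\theta'$ does not vanish, in the original time we have
\[\Theta(t)\ge c_1\kappa t.\]

\medskip
\textbf{Stretching of level arcs.}
Let $t\ge t_1:=\Theta_0/(c_1\kappa)$, and let $G_t$ be the set given by Theorem~\ref{thm:typical} at the corresponding time. Let $I_t$ be the compact set of those $h\in I$ for which $b_h$ meets $G_t$. By \eqref{eq:coarea} applied to $I\setminus I_t$, we have $|I_t|\ge|I|/2$.

Fix $h\in I_t$. Choose $x\in b_h\cap G_t$, and let $z\in b_h$ be given by Theorem~\ref{thm:typical}. Let $(\phi_{t'})$ be the isotopy of $\T^2$ induced by the flow, and set
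\[g_{t'}(y)=\phi_{t'}(y+\Psi(z))-\phi_{t'}(\Psi(z)),\qquad 0\le t'\le t.\]
This isotopy starts at the identity and fixes $0$. Let $\beta$ be the subarc of $\Psi(b_h)$ from $\Psi(z)$ to $\Psi(x)$, translated by $-\Psi(z)$. It satisfies the hypotheses of Theorem~\ref{thm:stretch}, because $B$ has diameter less than $1/2$ and the flow is smooth in the interior of $M$. The lifted trajectory of its endpoint is $X-Z$. The arc $g_t(\beta)$ is a translate of a subarc of $\Psi(\Phi_t(b_h))$. Theorems~\ref{thm:stretch} and~\ref{thm:typical} give
\[C_0\len\Phi_t(b_h)\ge\len g_t(\beta)\ge2^{\Theta(t)/4-2}.\]

The arc $\Phi_t(b_h)$ is contained in the level set $\{\omega(t)=h\}$. By the coarea formula,
\[\|\nabla\omega(t)\|_{L^1}\ge\int_{I_t}\len\Phi_t(b_h)\,\dd h\ge\frac{|I|}{8C_0}\,2^{c_1\kappa t/4}.\]
This is \eqref{eq:growth} for $t\ge t_1$, with $\lambda=c_1\kappa(\log2)/4$.

For $t\le t_1$, let $\overline\omega$ be the mean of the vorticity. The Poincar\'e inequality bounds $\|\nabla\omega(t)\|_{L^1}$ from below by a multiple of $\|\omega(t)-\overline\omega\|_{L^1}$. This last norm is constant in time, and is bounded away from zero on $\mathcal N$ if $\mathcal N$ is small. Decreasing $c$, we obtain \eqref{eq:growth} for all $t\ge0$.
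\end{proof}

\subsection{Closed surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Let $M$ be the half of $S$ on which $\omega_0\ge0$. The restriction of $\omega_0$ to $M$ is nonzero and vanishes on $\partial M$, so it is not constant.

Since $\omega_0$ is odd, it has zero mean, and the Poisson equation on $S$ provides a smooth odd function $\psi$ such that the field $v_0$ defined by $\iota_{v_0}\dA=\dd\psi$ has vorticity $\omega_0$. As $\sigma^*\dA=-\dA$, this field is $\sigma$-invariant. The function $\psi$ vanishes on $\partial M$. So $v_0|_M$ is admissible, and it has zero rotation vector by \eqref{eq:stokes}.

The involution $\sigma$ is anticonformal. By Schwarz reflection, the forms $\xi_i$ of $M$ extend to harmonic forms on $S$ with $\sigma^*\xi_i=-\xi_i$. Each $H_a$ therefore extends to a smooth $\sigma$-invariant field on $S$, with zero divergence and zero vorticity.

Take $a$ of irrational slope and large norm, and solve \eqref{eq:euler} on $S$ with initial velocity $H_a+v_0$. By uniqueness, the solution is $\sigma$-invariant at all times. It is then tangent to the fixed set of $\sigma$, and restricts to a solution on $M$. Theorem~\ref{thm:open} gives \eqref{eq:growth}.

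For the last statement, let $M$ be a hyperbolic surface of genus one with $g-1$ geodesic boundary components. Its double $S$ is a closed hyperbolic surface of genus $g$. Let $\omega_0$ be the odd extension of a positive first Dirichlet eigenfunction of $M$. This is an eigenfunction of the Laplacian of $S$, so $\omega_0$ and $v_0$ are real analytic. The harmonic field $H_a$ is real analytic as well.
\end{proof}

\end{document}
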